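\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\bPhi}{\mathbf{\Phi}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Eis}{Eis}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
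\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Non-vanishing of central Hecke $L$-values over totally imaginary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be any finite extension of a CM field. We consider Hecke characters of $L$ moving in the anticyclotomic direction, either through increasing parallel weights or through a $\Z_p$-tower at an ordinary prime. We prove that only finitely many of their central $L$-values vanish, provided that no symplectic constituent of the induced representation has root number $-1$. For $L$ imaginary quadratic such results are due to Greenberg and Rohrlich. The proof transports the vanishing of a $p$-adic $L$-function to other primes, and contradicts it by a class number formula for an Eisenstein cocycle.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
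\tableofcontents

\section{Introduction}

Once the critical values of an $L$-function are known to be algebraic up to a period, the next question is which of them are zero. The difficulty lies at the centre of the functional equation.

The model case is that of an elliptic curve over $\Q$ with complex multiplication by an imaginary quadratic field $k$. Let $\psi_E$ be its Hecke character. Greenberg \cite{Gr83,Gr85} proved that
\[
L(\psi_E^{2j+1},j+1)\neq 0
\]
for all but finitely many of the $j\geq 0$ for which the root number is $+1$. Rohrlich \cite{Ro} proved the corresponding statement for $L(\psi_E\xi,1)$, where $\xi$ runs through the anticyclotomic characters of $k$ of $p$-power conductor.

Now replace $k$ by an arbitrary finite extension $L$. Bergeron, Charollois and Garc\'ia \cite{BCG} computed the critical values of Hecke $L$-functions of $L$ by means of an Eisenstein cocycle. Kings and Sprang \cite{KS} proved algebraicity and $p$-adic interpolation for all extensions of CM fields. Neither result says whether the central values are zero. The averaging arguments of Greenberg and Rohrlich are not available either: the first $J$ odd powers of a character have analytic conductor up to about $J^{[L:\Q]}$, so the family is far too thin when the degree is large.

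In this paper we prove non-vanishing theorems of both kinds with no restriction on $L$.

\subsection{Non-vanishing of central values}
Let $K$ be a CM field, $\Sigma$ a CM type of $K$ and $L/K$ a finite extension. For $\alpha\in L$ let $\N_\Sigma(\alpha)$ be the product of the $\sigma(\alpha)$ over the embeddings $\sigma$ of $L$ that extend an element of $\Sigma$. After shrinking $K$ we may and do assume that $\Sigma$ is primitive. We say that a Hecke character $\phi$ of $L$ has \emph{type} $j\geq 0$ if
\[
\phi((\alpha))=\frac{\overline{\N_\Sigma(\alpha)}^{\,j}}{\N_\Sigma(\alpha)^{j+1}}
\]
for $\alpha$ congruent to $1$ modulo the conductor. The centre for $L(\phi,s)=\sum\phi(\fa)\N\fa^{-s}$ is then $s=0$.

The unitary character $\phi^u=\phi\cdot\N^{1/2}$ induces a representation $\Ind_L^\Q\phi^u$ of the Weil group of $\Q$. We call $\phi$ \emph{obstructed} if this representation has an irreducible symplectic constituent with root number $-1$, and \emph{unobstructed} otherwise.

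\begin{theorem}\label{T1}
Fix $L$, $\Sigma$ and a non-zero ideal $\ff$ of $\cO_L$. Among all unobstructed Hecke characters $\phi$ of $L$ of conductor dividing $\ff$ and of any type $j\geq0$, only finitely many satisfy $L(\phi,0)=0$.
\end{theorem}

If the maximal CM subfield of $L$ is imaginary quadratic, this covers every algebraic Hecke character that has a central critical value, up to conjugation and powers of the norm. In general it covers the values $L(\psi_A^{2j+1},j+1)$, where $\psi_A$ is a Hecke character of a CM abelian variety of any dimension over any number field containing the reflex field.

Next fix a prime $p$ and an embedding $\overline\Q\to\C_p$ for which $\Sigma$ is ordinary. The $p$-adic avatar of a character of $K$ of infinity type $\overline{\N_\Sigma}/\N_\Sigma$ cuts out, modulo torsion, a $\Z_p$-extension of $K$ (see \S\ref{S:notation}). Let $\Gamma$ be its Galois group. For $K=k$ imaginary quadratic, $p$ is a split prime and this is the anticyclotomic $\Z_p$-extension.

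\begin{theorem}\label{T2}
Let $\phi$ be an unobstructed Hecke character of $L$ of type $j\geq0$. Then $L(\phi\xi,0)\neq0$ for all but finitely many characters $\xi$ of $\Gamma$ of finite order.
\end{theorem}

Let $E$ be an elliptic curve over $L\supset k$ with complex multiplication by $k$. Then $\psi_E^{-1}$ has type $0$, and factoring the $L$-function of $E$ over each layer of the tower gives the following.

\begin{corollary}
Suppose that $\psi_E^{-1}$ is unobstructed. Let $p$ split in $k$, and let $k_n$ be the layers of the anticyclotomic $\Z_p$-extension. Then $\ord_{s=1}L(E/Lk_n,s)$ is bounded as $n\to\infty$.
\end{corollary}

\noindent{\it Remark.} The hypothesis on root numbers is the natural one. An obstructed $\phi$ has $L(\phi,0)=0$ as soon as the $L$-functions of the constituents of $\Ind_L^\Q\phi^u$ have no pole at the centre. This is predicted by the Artin--Weil holomorphy conjecture, and it holds when the constituents are monomial, for instance when $\Ind_L^\Q\phi^u$ is irreducible. The hypothesis is also often automatic. Suppose that a prime $q$ splits completely in $L$ and that $\phi$ ramifies at exactly one place above $q$. Then the action of inertia shows that $\Ind_L^\Q\phi^u$ is irreducible and not self-dual, so $\phi$ is unobstructed. We prove nothing about derivatives in the obstructed case, or about towers at non-ordinary primes.

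\subsection{A class number formula for the Eisenstein cocycle}
The proof has two parts. Suppose that infinitely many central values vanish. Then a $p$-adic $L$-function vanishes along a whole line, and so do the complex $L$-values in all weights. The same complex values are the moments of a $q$-adic measure for every completely split prime $q$. That measure vanishes too, and hence so do the $L$-values of certain twists ramified at $q$. Repeating the argument, we obtain the vanishing of twists that are tamely ramified at arbitrarily many primes.

The second part produces such a twist with non-zero $L$-value. We choose a large prime $\ell$ and an extension $H/L$ over which $\phi$ is trivial modulo $\ell$. Over $H$ the Eisenstein cocycle does not extend across the origin, and the obstruction is the equivariant self-intersection of the zero section of a CM abelian scheme. We show that modulo $\ell$ this class is a non-zero volume form on a group of local units. It follows that the leading term of the $L$-values of tame twists is a regulator, which is non-zero when a Selmer group vanishes (Theorem \ref{T:CNF}). In Section \ref{S:Selmer} we choose the twist so as to kill this Selmer group. The only obstacles are parities, and Section \ref{S:root} identifies them with root numbers.

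\subsection*{Relation to other works}
Rohrlich's theorem was extended to imaginary quadratic fields of any class number by Jia \cite{Jia}. When $L$ is a CM field, the work of Hida \cite{Hida} and Hsieh \cite{Hsieh} on $\mu$-invariants gives non-vanishing on a Zariski dense set of anticyclotomic characters in $[L:\Q]/2$ variables. This does not control a given line. Burungale, He, Tian and Ye \cite{BHTY} treat self-dual characters of CM fields along the line ramified at one prime of degree one of the real subfield. These works use Hilbert modular varieties or definite quaternion algebras, and so need $L$ to be CM. Eischen \cite{Eischen} deduces non-vanishing of twists from $p$-adic interpolation when a non-central critical value is available. I know of no earlier result like Theorems \ref{T1} and \ref{T2} for general $L$.

Several ingredients are borrowed. The use of $p$-adic interpolation to pass from infinitely many zeros to a whole family goes back to Greenberg \cite{Gr83}. Our cocycle is a variant of the equivariant coherent class of \cite{KS}, and we compute it with the Mathai--Quillen form \cite{MQ}, as in \cite{BCG}. The local cocycles of \S\ref{S:eval} are those of Spie{\ss} \cite{Sp} and Dasgupta--Spie{\ss} \cite{DS}. Theorem \ref{T:CNF} is modelled on the refined class number formula of Gross \cite{Gross} (see Hirose \cite{Hirose}), on Colmez's residue formula \cite{Colmez}, and on the Kummer criterion of Coates and Wiles \cite{CW}. Killing Selmer groups by twisting is a method of Mazur and Rubin \cite{MR10}. Kriz and Nordentoft \cite{KN} deduce non-vanishing of tame twists of modular forms from leading terms modulo $\ell$.

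\subsection{Notation and conventions}\label{S:notation}
Number fields are subfields of $\overline\Q\subset\C$. Hecke characters are also viewed as idele class characters, with $\phi_v(\varpi_v)=\phi(v)$ at unramified places. Composition with a norm map is omitted from the notation. Uniformisers correspond to arithmetic Frobenius elements. Given an embedding $\overline\Q\to\C_p$, the avatar $\hat\phi$ is the Galois character with $\hat\phi(\mathrm{Frob}_v)=\phi(v)$. We write $W(\cdot)$ for the global root number of the unitary normalisation.

For a field containing $K$, we write $\Sigma_p$ for the set of its places induced by embeddings extending $\Sigma$, and $\overline\Sigma_p$ for the set induced by the other embeddings. The type $\Sigma$ is \emph{ordinary} if these sets are disjoint. This holds whenever $p$ splits completely in $K$.

For a quadratic extension $M/M^+$ we write $c$ for its involution and $\eta$ for its quadratic character. A Hecke character of $M$ is \emph{conjugate-symplectic} if it restricts to $\eta|\cdot|$ on the ideles of $M^+$. Let $K^+$ be the real subfield of $K$, and fix a conjugate-symplectic character $\psi$ of $K$ of type $0$.

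Fix an ordinary $p$ for the rest of the paper. Then $\N_\Sigma$ is a product of local norms to $\Q_p$, so the image of the avatar of $\psi/\psi^c$ is the product of $\Z_p$ and a finite group. Its torsion-free quotient is $\Gamma$, and $c$ acts on $\Gamma$ by inversion. Multiplying $\psi/\psi^c$ by a character of finite order, we obtain a Hecke character $\nu$ of $K$, of infinity type $\overline{\N_\Sigma}/\N_\Sigma$, whose avatar factors through $\Gamma$. Multiplication by $\nu$ raises the type by one.

For a prime $\ell$ we put $\F=\overline\F_\ell$ and write $\omega$ for the cyclotomic character modulo $\ell$. All modules and cohomology classes with coefficients in $\F$ that come from Galois groups are defined over a finite subfield.

\section{Eisenstein cocycle}

In this section $H$ is an extension of $K$ of degree $2d$ over $\Q$, with class number $h_H$. We fix a prime $\ell\geq5$ and an isomorphism $\C\simeq\C_\ell$ for which $\Sigma$ is ordinary, and we assume that
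\begin{equation}\label{E:nomu}
\mu_\ell\not\subset H_w\qquad\text{for all } w\in\Sigma_\ell .
\end{equation}
Let $\lambda:G_H\to\F$ be a homomorphism unramified at $\ell$, with local components $\lambda_v:H_v^\times\otimes\F\to\F$. Let $A_\lambda(H)$ be the group of $a\in H^\times\otimes\F$ such that
\begin{itemize}
\item $a$ is trivial in $H_w^\times\otimes\F$ for $w\in\Sigma_\ell$;
\item $\lambda_v(a)=0$ at the places $v$ where $\lambda$ ramifies;
\item $\ord_v(a)=0$ at all other finite places.
\end{itemize}

\begin{theorem}\label{T:CNF}
Let $\phi$ be an everywhere unramified Hecke character of $H$ of type $0$ whose $\ell$-adic avatar has trivial reduction. Let $\kappa_1,\dots,\kappa_m:G_H\to\Z/\ell^n$ be homomorphisms unramified at $\ell$, and let $\lambda=\sum x_i\kappa_i$ with $x_i\in\F$. Assume that
\begin{enumerate}
\item $\lambda$ ramifies at every place where some $\kappa_i$ ramifies;
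\item the number $r_0$ of these places satisfies $2\leq r_0<\ell^n-h_H$;
\item $A_\lambda(H)=0$.
\end{enumerate}
Then there are $\zeta_1,\dots,\zeta_m\in\mu_{\ell^n}$, with $\zeta_1\neq1$, such that $L(\phi\,\zeta_1^{\kappa_1}\cdots\zeta_m^{\kappa_m},0)\neq0$.
\end{theorem}

\subsection{Definition of the cocycle}
Since $\lambda$ is ramified, every ideal class contains infinitely many primes $v$ with $\lambda(\mathrm{Frob}_v)\neq0$. Add at most $h_H$ such primes to the ramified places of $\lambda$ so as to obtain a set $Q$, prime to $\ell$, that generates the class group. Put $r=|Q|$, so that $2\leq r<\ell^n$. Let $\cO_Q$ be the ring of $Q$-integers and $H_Q=\prod_{v\in Q}H_v$.

Choose a prime $\fc\notin Q$ of large residue characteristic with $\N\fc\not\equiv0,1\bmod\ell$. The group
\[
E=\{u\in\cO_Q^\times\mid u\equiv1\bmod\fc\}
\]
is free abelian of rank $d+r-1$, and its index in $\cO_Q^\times$ is prime to $\ell$. Put $E_0=E\cap\cO_H^\times$.

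Embed $H$ in $\C^d$ using $\Sigma$. Let $R$ be the valuation ring of a large enough finite extension of $\widehat{\Q_\ell^{\rm nr}}$. There is an abelian scheme $\cA/R$ with complex multiplication by $\cO_H$ and $\cA(\C)=\C^d/\cO_H$. For a fractional ideal $\fa$ put $\cA_\fa=\fa\otimes\cA$. If $\fa$ is supported on $Q$, with closure $\fa_Q$ in $H_Q$, then
\[
\cA_\fa(\C)=(\C^d\times H_Q/\fa_Q)/\cO_Q,\qquad \cA_{\fc\fa}(\C)=(\C^d\times H_Q/\fa_Q)/\fc\cO_Q .
\]
These $\cA_\fa$ form a tower of \'etale isogenies on which $E$ acts. For $\xi\in H_Q$ the point $(0,\xi)$ extends to a torsion section of $\cA_\fa$ and of $\cA_{\fc\fa}$. Distinct sections of this kind are disjoint.

All these schemes have the same completed local ring along the zero section. Let $\hat\cA$ be its spectrum, $\hat\Omega$ its module of $d$-forms, and $\Omega_0$ the fibre of $\hat\Omega$ along the zero section. An element $u\in E$ acts on $\Omega_0$ by $\N_\Sigma(u)^{-1}$. The local cohomology of $\hat\Omega$ along the zero section is a single module $I$, in degree $d$. It contains the $E$-invariant fundamental class $\delta$. In the derived category of $R[E]$-modules we obtain the \emph{self-intersection class}
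\[
e:R\xrightarrow{\ \delta\ }I\longrightarrow\hat\Omega[d]\longrightarrow\Omega_0[d],\qquad e\in H^d(E,\Omega_0).
\]

The map $\cA_{\fc\fa}\to\cA_\fa$ is an \'etale cover with group $\cO_Q/\fc$. For a non-trivial character $\theta$ of this group, let $\cK_\theta$ be the $\theta^{-1}$-eigensheaf in the direct image of $\Omega^d$. On each fibre of $\cA_\fa$ it is a non-trivial torsion line bundle, so
\begin{equation}\label{E:acyclic}
R\Gamma(\cA_\fa,\cK_\theta)=0 .
\end{equation}
The sheaves $\cK_\theta$ are compatible with the tower and with the action of $E$. The lift of $(0,\xi)$ to the cover identifies the completion of $\cK_\theta$ along this section with $\hat\Omega$.

Let $\cS$ be the module of locally constant, compactly supported functions $H_Q\to R$, with $(ug)(\xi)=g(u^{-1}\xi)$. Let $\cS^*$ be the kernel of evaluation at $0$, and let $\partial:R\to\cS^*[1]$ be the connecting morphism. Using Godement resolutions, form the complex of $R[E]$-modules
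\[
\mathcal D=\varinjlim_{\fa,C}R\Gamma(\cA_\fa-C,\cK_\theta).
\]
Here $C$ runs through the compact open subsets of $H_Q$ stable under translation by $\fa_Q$, viewed as finite sets of sections. Define $\mathcal D^*$ in the same way, using only the $C$ with $0\notin C$. By \eqref{E:acyclic} and the localisation sequence, $\mathcal D$ and $\mathcal D^*$ have cohomology only in degree $d-1$, equal to $\cS\otimes I$ and $\cS^*\otimes I$ respectively. We define
\[
\bPhi_\theta:\cS^*\xrightarrow{\ \otimes\delta\ }\cS^*\otimes I\simeq\mathcal D^*[d-1]\longrightarrow\Omega_0[d-1],\qquad \bPhi=\sum_{\theta\neq1}\bPhi_\theta,
\]
where the last arrow is restriction to the zero section.

\begin{lemma}\label{L:boundary}
We have $\bPhi\circ\partial=\pm(\N\fc-1)\,e$.
\end{lemma}

\begin{proof}
Restriction to $\hat\cA$ maps the arrow $\mathcal D^*\to\mathcal D$ to the arrow $R\Gamma(\hat\cA,\hat\Omega)\to R\Gamma(\hat\cA-0,\hat\Omega)$. Both cones are $I[1-d]$, and by excision the induced map between them is the identity. Hence the composite $I\to\cS^*\otimes I[1]\to\hat\Omega[d]$ is the canonical morphism, up to a sign depending only on $d$. Thus $\bPhi_\theta\circ\partial=\pm e$ for each $\theta$.
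\end{proof}

\subsection{Eisenstein series}
We now compute $\bPhi_\theta$ over $\C$. For $z\in\C^d$ and $y\in\R_{>0}^d$ put $D=\bar\partial_z+d_y$ and
\[
\Psi(z,y)=\bigwedge_{i=1}^d e^{-y_i|z_i|^2}D(y_i\bar z_i)\ \otimes\ dz_1\wedge\dots\wedge dz_d .
\]
This form is $D$-closed, and it is invariant under $(z_i,y_i)\mapsto(u_iz_i,|u_i|^{-2}y_i)$ for $u_i\in\C^\times$. For $g\in\cS\otimes\C$ consider the theta series
\[
\Theta(g)=\sum_{x\in\cO_Q}\theta(x)\,g(\xi+x)\,\Psi(z+x,y).
\]
Let $T$ be the space of rays in $\R_{>0}^d$. The periodic function $x\mapsto\theta(x)g(\xi+x)$ has mean zero. By Poisson summation, $\Theta(g)$ therefore decreases rapidly as $y\to0$ along a ray. It also decreases rapidly as $y\to\infty$, away from the torsion points in the support of $g$. Integration along the rays gives a $D$-closed $\cK_\theta$-valued form $\Eis(g)$ of degree $d-1$ on $(\cA_\fa(\C)-\operatorname{supp}g)\times T$, for $\fa$ small. The map $\Eis$ is $E$-equivariant.

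\begin{proposition}\label{P:Eis}
Up to a non-zero constant depending only on $d$, the morphism $\bPhi_\theta\otimes\C$ is represented by the map sending $g\in\cS^*\otimes\C$ to the closed $\Omega_0$-valued form $\Eis(g)|_{\{0\}\times T}$.

Suppose that $g$ is supported on $H_Q^\times$ and that $g(u\xi)=\N_\Sigma(u)g(\xi)$ for $u\in E_0$. Then the series
\begin{equation}\label{E:series}
\sum_{x\in(\cO_Q-0)/E_0}\frac{\theta(x)g(x)}{\N_\Sigma(x)\,|\N_\Sigma(x)|^{2s}}
\end{equation}
extends to an entire function. Its value at $s=0$, times $\pm dz_1\wedge\dots\wedge dz_d$, is the integral of this form over $T/E_0$.
\end{proposition}

\begin{proof}
Since $T$ is contractible, the $D$-complex of smooth $\cK_\theta$-valued forms in $d\bar z$ and $dy$ on $(\cA_\fa(\C)-C)\times T$ computes the analytic cohomology of $\cK_\theta$ on $\cA_\fa(\C)-C$. By \eqref{E:acyclic} and GAGA this cohomology is concentrated in degree $d-1$, where it is the sum of the local cohomology groups at the points of $C$. Restriction to $\{0\}\times T$ computes restriction to the origin. A morphism in the derived category from a module to a complex with cohomology only in degree $0$ is determined by its effect on cohomology. So for the first claim it suffices to find the local classes of $\Eis(g)$, at a fixed point of $T$.

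Near $(0,\xi)$, the form $\Eis(g)$ differs by a smooth form from $g(\xi)$ times the integral of $\Psi$ along the ray. That integral is a non-zero constant times the Bochner--Martinelli kernel for the metric $\sum y_i|z_i|^2$, and this kernel represents $\delta$. The first claim follows.

At the origin, the term indexed by $x$ in $\Theta(g)$ is $\theta(x)g(x)\prod_i\bar x_ie^{-y_i|x_i|^2}dy_i$, in the basis $dz_1\wedge\dots\wedge dz_d$ of $\Omega_0$. The integral of $(y_1\cdots y_d)^s\Theta(g)$ over $\R_{>0}^d/E_0$ converges for every $s$, because $T/E_0$ is compact. For $\mathrm{Re}(s)\gg0$ it unfolds to $\Gamma(1+s)^d$ times \eqref{E:series}. Now take $s=0$.
\end{proof}

\subsection{Evaluation on $Q$-units}\label{S:eval}
Let $R'$ be an $R$-algebra. Let $f_v:H_v^\times\to R'^\times$, for $v\in Q$, be locally constant characters whose product $f$ restricts to $\N_\Sigma$ on $E$. Let $E$ act on functions on $H_v$ by $(u*g)(\xi)=f_v(u)g(u^{-1}\xi)$. Then
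\[
c_v(u)=f_v\cdot(\mathbf 1_{u\cO_v}-\mathbf 1_{\cO_v})
\]
is a $1$-cocycle with values in the compactly supported functions on $H_v^\times$. The cup product of the $c_v$ lies in $H^r(E,\cS^*\otimes R'(f))$. The module $\Omega_0\otimes R'(f)$ is trivial, so after choosing bases we may define
\[
\cL(f)=\bPhi\Bigl(\bigcup_{v\in Q}c_v\Bigr)\in H^{d+r-1}(E,\Omega_0\otimes R'(f))=R'.
\]
The formation of $\cL(f)$ commutes with homomorphisms of $R$-algebras.

\begin{proposition}\label{P:Lvalue}
Let $\phi'$ be a Hecke character of $H$ of type $0$, unramified outside $Q$. Take $R'=\C$ and $f_v=(\phi'_v)^{-1}$. If $L(\phi',0)=0$, then $\cL(f)=0$.
\end{proposition}

\begin{proof}
For $x\in\cO_Q-0$ let $\fa_x$ be the prime-to-$Q$ part of $(x)$. Then $f(x)/\N_\Sigma(x)=\phi'(\fa_x)$. In particular $f=\N_\Sigma$ on $E$.

Let $\ord:H_Q^\times\to\Z^r$ be the valuation map. Write $E=E_0\times E_1$, so that $\ord$ embeds $E_1$ in $\Z^r$ with finite index. The class $\bigcup c_v$ is the image of a generator of $H^r(\Z^r,\Z[\Z^r])$ under the equivariant map $g\mapsto f\cdot(g\circ\ord)$. The cap product of this generator with the fundamental class of $E_1$ is $\pm$ the sum of a set of representatives of $\Z^r/E_1$. Let $Y\subset H_Q^\times$ be the inverse image of that set. Then $\pm\cL(f)$ is the value of $\bPhi$ on the cycle $[E_0]\otimes f\mathbf 1_Y$.

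Apply Proposition \ref{P:Eis} to each of the finitely many pieces of $Y$ on which $\ord$ is constant. On such a piece $|\N_\Sigma(x)|^2$ is a constant multiple of $\N\fa_x$, and the constant does not affect the value at $s=0$. The sum $\sum_{\theta\ne1}\theta(x)$ equals $\N\fc-1$ if $\fc\mid\fa_x$ and $-1$ otherwise. Since $\cO_Q$ is principal, $\cL(f)$ is a constant multiple of
\[
[\cO_Q^\times:E]\,\bigl(\N\fc\cdot\phi'(\fc)-1\bigr)\,L_Q(\phi',0),
\]
where $L_Q$ is the $L$-function without its Euler factors at $Q$.
\end{proof}

\subsection{The self-intersection class}
Put $P=\prod_{w\in\Sigma_\ell}\cO_w$ and $U=P^\times$. By \eqref{E:nomu}, $U$ is the product of $\Z_\ell^d$ and a finite group of order prime to $\ell$. Since $\phi$ is unramified and $\hat\phi$ has trivial reduction, the norm $U\to\F_\ell^\times$ is trivial. In particular $E$ acts trivially on $\Omega_0\otimes\F$.

\begin{proposition}\label{P:euler}
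The image of $e$ in $H^d(E,\F)$ is the pull-back, under $E\to U$, of the cup product of a basis of $\Hom(U,\F)$.
\end{proposition}

\begin{proof}
We work on the special fibre and keep the notation $I$ and $\hat\Omega$. As $\Sigma$ is ordinary, the formal group is a formal torus whose character group is free of rank one over $P$. Its ring of functions is thus $\Lambda=\F[[P]]$, and $E$ acts on it through $U$. The residue pairing identifies $I$ with the continuous dual of $\Lambda$, that is, with the space $C(P)$ of locally constant functions $P\to\F$. It sends $\delta$ to $\mathbf 1_P$.

By the \v Cech description of local cohomology, the cone of $I[-d]\to\hat\Omega$ is built from $\Lambda$-modules on each of which some element of the maximal ideal is invertible. Hence $\Ext^j_\Lambda(I,\F)$ vanishes for $j\neq d$, and for $j=d$ it is spanned by the morphism $I\to\F[d]$ used to define $e$. By the Hochschild--Serre spectral sequence this morphism has only one $E$-equivariant refinement.

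These Ext groups may also be computed in the category of smooth $P$-modules, which are the $\Lambda$-modules supported at the maximal ideal. Shapiro's lemma then gives
\[
\Ext^d_P(I,\F)=\varprojlim_k H^d(\ell^kP,\F).
\]
The transition maps are corestrictions, which are bijective in top degree. The group $U$ acts on this line through the norm, hence trivially. So $\Ext^d_{P\rtimes U}(I,\F)$, taken in smooth modules, is a line, spanned by a class $\epsilon$ that induces our $E$-equivariant morphism. For $g\in I$ invariant under a closed subgroup $J\subset P\rtimes U$, write $\epsilon(g)\in H^d(J,\F)$ for the pull-back of $\epsilon$ along $g$. Then $e$ comes from $\epsilon(\mathbf 1_P)\in H^d(U,\F)$. It remains to prove that this class is non-zero.

Let $a\in P$ be a non-zero-divisor. Multiplication by $a$ identifies the pair $(P\rtimes U,C(P))$ with $(aP\rtimes U,C(aP))$. Under this identification the restriction of $\epsilon$ to the second pair is a scalar multiple of $\epsilon$. The scalar is non-zero for $a=\ell^k$, by the limit formula above. In particular $\epsilon(\mathbf 1_{aP})$ is a multiple of $\epsilon(\mathbf 1_P)$ in $H^d(U,\F)$. By inclusion and exclusion so is $\epsilon(\mathbf 1_U)$. It is therefore enough to show that $\epsilon(\mathbf 1_U)\neq0$.

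Put $U_k=1+\ell^kP$. The class $\epsilon(\mathbf 1_U)$ is the corestriction of $\epsilon(\mathbf 1_{U_k})\in H^d(U_k,\F)$, and corestriction is again bijective in degree $d$. Translate by $1\in P$ and divide by $\ell^k$. This shows that $\epsilon(\mathbf 1_{U_k})$ is a non-zero multiple of the pull-back of $\epsilon(\mathbf 1_P)\in H^d(P\rtimes U,\F)$ under the homomorphism
\[
U_k\longrightarrow P\rtimes U_k,\qquad u\longmapsto\bigl((u-1)/\ell^k,\,u\bigr).
\]
The restriction of $\epsilon(\mathbf 1_P)$ to $P$ is $\beta_1\cup\dots\cup\beta_d$ for a basis $(\beta_i)$ of $\Hom(P,\F)$. Extend the $\beta_i$ to $P\rtimes U_1$, trivially on $U_1$. Since $H^d(P,\F)=\varinjlim H^d(P\rtimes U_k,\F)$, the same formula holds on $P\rtimes U_k$ for $k$ large. The pull-backs $u\mapsto\beta_i((u-1)/\ell^k)$ form a basis of $\Hom(U_k,\F)$, so their cup product is non-zero.
\end{proof}

\subsection{Proof of Theorem \ref{T:CNF}}
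Let $\Delta=(\Z/\ell^n)^m$, with standard generators $\gamma_i$, and put $\kappa=(\kappa_i):G_H\to\Delta$. Take $R'=R[\Delta]$ and $f_v=\phi_v^{-1}[\kappa_v]^{-1}$. Map $R[\Delta]$ to $\F[t]/(t^r)$ by $[\gamma_i]\mapsto1+x_it$, which is allowed as $r<\ell^n$. We compute the image of $\cL(f)$. Number the places of $Q$ from $1$ to $r$.

Over $\F[t]/(t^r)$ we have $f_v\equiv1-t\lambda_v\bmod t^2$. Among the compactly supported functions on $H_v$ we can therefore write
\[
c_v(u)-(u*\mathbf 1_{\cO_v}-\mathbf 1_{\cO_v})=t\,b_v(u).
\]
Modulo $t$, the cochain $b_v$ is a cocycle and its value at $0\in H_v$ is $\lambda_v$. The values of $c_1$ vanish at $0$. So we may replace $c_v$ by $tb_v$ for $v\geq2$ without changing the class of the cup product with coefficients in $\cS^*$. This class is thus $t^{r-1}$ times the class of $c_1\cup b_2\cup\dots\cup b_r$ modulo $t$.

Modulo $t$ the latter cocycle is the coboundary of $\mathbf 1_{\cO_1}\cup b_2\cup\dots\cup b_r$, which has values in $\cS\otimes\F$ and lifts $\lambda_2\cup\dots\cup\lambda_r$. So its class is $\partial(\lambda_2\cup\dots\cup\lambda_r)$. Lemma \ref{L:boundary} now gives the class number formula
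\begin{equation}\label{E:CNF}
\cL(f)\longmapsto\pm(\N\fc-1)\,t^{r-1}\,\bigl\langle e\cup\lambda_2\cup\dots\cup\lambda_r,[E]\bigr\rangle .
\end{equation}

By Proposition \ref{P:euler}, the last factor is a non-zero multiple of the determinant of
\[
E\otimes\F\longrightarrow(U\otimes\F)\oplus\F^{r-1},\qquad u\longmapsto(u,\lambda_2(u),\dots,\lambda_r(u)).
\]
An element of the kernel is also killed by $\lambda_1$, by reciprocity. At a place of $Q$ where $\lambda$ is unramified, $\lambda_v$ is a non-zero multiple of $\ord_v$. As $E\otimes\F$ embeds in $H^\times\otimes\F$, the kernel embeds in $A_\lambda(H)=0$. So the right side of \eqref{E:CNF} is non-zero.

Suppose that the conclusion of the theorem fails. By Proposition \ref{P:Lvalue}, $\cL(f)\in R[\Delta]$ is killed by every character of $\Delta$ that is non-trivial on $\gamma_1$. It is then invariant under $\gamma_1$, hence divisible by $\sum_{a\bmod\ell^n}[\gamma_1]^a$. This element maps to $(x_1t)^{\ell^n-1}=0$, a contradiction. \qed

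\section{Selmer groups of tame twists}\label{S:Selmer}

\subsection{Good primes}
Consider finitely many Hecke characters $\phi$ of type $0$, of various extensions $L$ of $K$. Let $N/\Q$ be a finite Galois extension containing these fields, the values of these characters and the values of $\nu$. Let $\ell>8[N:\Q]$ be a prime that splits completely in $N$ and is prime to $ph_K$ and to the conductors. Fix $\C\simeq\C_\ell$. Each $\phi$ gives a character
\[
\chi=\chi_\phi:G_L\to\F_\ell^\times,\qquad\chi=\hat\phi^{-1}\bmod\ell .
\]
It equals $\omega$ on inertia at $\Sigma_\ell$ and is unramified at $\overline\Sigma_\ell$. We call $\ell$, with the chosen isomorphism, \emph{good} if for each $\phi$ and each $v\mid\ell$ the restriction of $\chi_\phi$ to $G_{L_v}$ is neither $1$ nor $\omega$.

\begin{lemma}\label{L:good}
Good primes exist.
\end{lemma}

\begin{proof}
Let $f$ be an even integer divisible by all the conductors, and put $D=[N:\Q]$. Consider the prime ideals $(\pi)$ of $N$ of prime norm $\ell$, where $\pi\equiv1\bmod f$ and all conjugates of $\pi$ have absolute value at most $X$. By the prime ideal theorem for ray classes and the unit theorem, there are $\gg X^D/\log X$ of them. Choose $\C\simeq\C_\ell$ inducing $(\pi)$.

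For a place $v\mid\ell$ of $L$ we have $\phi(v)^{-1}=\prod_{\sigma\in S}\sigma\pi$, where $S$ consists of half of the elements of $\Gal(N/\Q)$. If $1\notin S$, then $\chi$ is unramified at $v$ and sends Frobenius to this product modulo $\pi$. If $1\in S$, then $\omega\chi^{-1}$ is unramified at $v$ and sends Frobenius to $\prod_{\sigma\notin S}\sigma\pi$. So it suffices to find $\pi$ of large norm such that $\prod_{\sigma\in S}\sigma\pi\not\equiv1\bmod\pi$ for every non-empty $S$.

Write $\pi=x+a$ with $a\in f\Z$, where $x\equiv1\bmod f$ lies in a set of $O(X^{D-1})$ representatives of size $O(X)$. Then $\sigma\pi\equiv\sigma x-x\bmod\pi$. If $\pi$ fails the condition, it divides
\[
\prod_{S\neq\emptyset}\Bigl(\prod_{\sigma\in S}(\sigma x-x)-1\Bigr).
\]
This number is congruent to $1$ modulo $2$, so it is non-zero, and it has $O(\log X)$ prime divisors. Only $O(X^{D-1}\log X)$ prime ideals are excluded.
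\end{proof}

Fix one of the characters $\phi$ and a good prime $\ell$. Let $H$ be the fixed field of $\ker\chi$. It satisfies \eqref{E:nomu}. Indeed, if $\omega=\chi^a$ on $G_{L_v}$ with $v\in\Sigma_\ell$, then restriction to inertia gives $a\equiv1\bmod\ell-1$, and this is excluded. The avatar of the pull-back of $\phi$ to $H$ takes values in the torsion-free group $1+\ell\Z_\ell$, so this pull-back is everywhere unramified.

Let $N'$ be the Galois closure of $HN(\mu_\ell)$ over $\Q$. It is abelian over $N$ of exponent dividing $\ell-1$, so $G=\Gal(N'/\Q)$ has order prime to $\ell$. Put $N_n=N'(\mu_{\ell^n})$.

We treat two cases at once. In each we have a quadratic extension $M/M^+$ with $K\subset M\subset L$, and an integer $m_\sigma$ for every embedding $\sigma:M\to\overline\Q$, with $m_{\sigma c}=-m_\sigma$.
\begin{itemize}
\item[(I)] $M=K$ and $M^+=K^+$. We put $m_\sigma=-1$ for $\sigma\in\Sigma$ and $m_\sigma=1$ otherwise.
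\item[(II)] $M=L=M^+K$, where $M^+\supset K^+$ is not totally real, and $\phi$ is conjugate-symplectic. We put $m_1=1$, $m_c=-1$ and $m_\sigma=0$ otherwise.
\end{itemize}
Case (I) gives the main theorems. Case (II) serves to compare parities with root numbers.

\subsection{Twisting characters}
Fix $n\geq1$ and an isomorphism $\mu_{\ell^n}\simeq\Z/\ell^n$. Let $\fq$ be a prime of $\overline\Q$ whose residue characteristic $q$ splits completely in $N_n$. For $x\in N^\times$ prime to $\fq$, let $\log_\fq x\in\Z/\ell^n$ be the $\ell^n$-th power residue symbol. It is the value at $\mathrm{Frob}_\fq$ of the Kummer cocycle of $x$.

Let $S$ be a finite $c$-stable set of primes of $M$ that generates the class group. Let $g_1,g_2\in G_{N_n}$ act in the same way on the $\ell^n$-th roots of all elements of $N$. By Chebotarev's theorem choose $\fq_1,\fq_2$ whose Frobenius elements agree with $g_1,g_2$ on a finite extension of $N_n$, as large as we please. We take their residue characteristics $q_1,q_2$ distinct and large. The expression
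\begin{equation}\label{E:kappa}
\kappa((\alpha))=\sum_\sigma m_\sigma\bigl(\log_{\fq_1}\sigma\alpha-\log_{\fq_2}\sigma\alpha\bigr)
\end{equation}
then vanishes on $S$-units. So it extends uniquely to a character of the ideals prime to $q_1q_2$ that kills $S$. This is a ray class character $\kappa:G_M\to\Z/\ell^n$ with $\kappa^c=-\kappa$, locally trivial at $S$. Both $\kappa$ and $\kappa\bmod\ell$ ramify exactly at the places $\sigma^{-1}(\fq_i)$ with $m_\sigma\neq0$. We call such characters \emph{standard}. In case (I) we have
\begin{equation}\label{E:nu}
\kappa=\log_{\fq_1}\circ\,\nu-\log_{\fq_2}\circ\,\nu ,
\end{equation}
because the two sides agree on principal ideals and $\ell\nmid h_K$.

In case (II) we need one more kind of character. Since $\ell$ is unramified in $L$, we can choose a large prime $v$ of $M^+$, inert in $M$, with $\N v\equiv-1\bmod\ell^n$. Let $w$ be the prime above it. The composite of $\chi$ with the transfer is $\eta\omega$, so $\chi(\mathrm{Frob}_w)=1$. Let $l:(\cO_M/w)^\times\to\Z/\ell^n$ be surjective. It satisfies $l(c\alpha)=-l(\alpha)$.

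The group $H^1(\Gal(N_n/M),\mu_{\ell^n})$ vanishes, because a normal subgroup of order prime to $\ell$ has no invariants on $\mu_{\ell^n}$. By Kummer theory we can therefore choose $\fq$ with $\log_\fq u=-l(u)/2$ for all $S$-units $u$. As before, the formula
\[
\kappa((\alpha))=l(\alpha)+\log_\fq\alpha-\log_\fq c\alpha
\]
defines a character with $\kappa^c=-\kappa$. It is totally ramified at $w$ and at two split places, and unramified elsewhere. We say that it is of \emph{inert type}.

By a \emph{twist} we mean a sum $\lambda=\sum_{i=1}^m x_i\kappa_i:G_M\to\F$ with $m\geq1$ and $x_i\in\F^\times$, subject to two conditions. First, the $\kappa_i$ are standard, except that in case (II) $\kappa_1$ may be of inert type. Second, different $\kappa_i$ ramify above disjoint sets of rational primes. Put $\iota=1$ if $\kappa_1$ is of inert type and $\iota=0$ otherwise. Every place where a twist ramifies splits completely in $H(\mu_{\ell^n})$.

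\subsection{Selmer groups}
Let $\rho$ be a direct summand of the semisimple $G_M$-module
\[
\Ind_H^M\F=\bigoplus_{i\bmod\ell-1}\Ind_L^M\chi^i ,
\]
and let $\lambda$ be a twist or $0$. Let $B_\lambda(\rho)\subset H^1(M,\rho)$ consist of the classes that are arbitrary at $\Sigma_\ell$, lie in $\lambda_v\otimes\rho$ where $\lambda$ ramifies, and are unramified elsewhere. Let $A_\lambda(\rho)\subset H^1(M,\rho^*(1))$ be the dual Selmer group. Define $B^0_\lambda(\rho)$ and $A^0_\lambda(\rho)$ in the same way, but with no condition on $B^0_\lambda(\rho)$ at any place above $\ell$. By Shapiro's lemma and Kummer theory,
\begin{equation}\label{E:shapiro}
A_\lambda(\Ind_H^M\F)=A_\lambda(H).
\end{equation}

We use the Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW}. For a Selmer group $B$ with local conditions $B_v$ and dual Selmer group $A$, it reads
\[
\dim B-\dim A=h^0(\rho)-h^0(\rho^*(1))+\sum_v\bigl(\dim B_v-h^0_v(\rho)\bigr),
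\]
where the sum includes the infinite places. By \eqref{E:nomu}, each of the $[M:\Q]/2$ places of $\Sigma_\ell$ contributes $\dim\rho$. Each complex place contributes $-\dim\rho$. So for $\rho$ irreducible
\begin{equation}\label{E:GW}
\dim B_\lambda(\rho)-\dim A_\lambda(\rho)=\begin{cases}1&\text{if }\rho=1,\\0&\text{otherwise.}\end{cases}
\end{equation}

Let $\rho$ be irreducible and put $\tilde\rho=\Ind_M^{M^+}\rho$. We say that $\rho$ has \emph{level} $i$ if it occurs in $\Ind_L^M\chi^i$. Inertia above $\ell$ then acts on $\tilde\rho$ through $\omega^i$ and $1$, and on $\tilde\rho^*(1)$ through $\omega^{1-i}$ and $\omega$. This has two consequences.
\begin{itemize}
\item Either $\tilde\rho$ is irreducible, or $i=0$ and $\tilde\rho=\pi\oplus\pi\eta$ with $\pi\not\simeq\pi\eta$ irreducible.
\item The modules $\tilde\rho$ and $\tilde\rho^*(1)$ have no common constituent, unless $i=1$ and they are isomorphic.
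\end{itemize}
In this last case we call $\rho$ \emph{self-dual}. There is then a perfect equivariant pairing $\tilde\rho\times\tilde\rho\to\F(1)$, symmetric or alternating, for which $\rho$ is isotropic. We call $\rho$ \emph{symplectic} if the pairing is alternating.

For any $G_M$-module $\rho$, let $s(\rho)$ be the dimension of the space of classes in $H^1(M,\rho)$ that are unramified outside $\ell$ and trivial at $\overline\Sigma_\ell$. In level $1$ there is no unramified cohomology at $\overline\Sigma_\ell$, because $\ell$ is good. Hence $s(\rho)=\dim B_0(\rho)$. Conjugating $A_0(\rho)$ by $c$ and using \eqref{E:GW}, we get
\begin{equation}\label{E:dual}
s\bigl((\rho^*(1))^c\bigr)=s(\rho)\qquad\text{in level }1.
\end{equation}

\begin{lemma}\label{L:parity}
If $\rho$ is self-dual, the pairing identifies $A_\lambda(\rho)$ with $B_\lambda(\rho)$. If $\rho$ is symplectic, then $\dim B_\lambda(\rho)\equiv s(\rho)+\iota\bmod2$.
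\end{lemma}

\begin{proof}
We check that each local condition on $H^1(M^+,\tilde\rho)=H^1(M,\rho)$ is its own orthogonal complement. Above $\ell$ the condition is the first summand of $H^1(M_v,\rho)\oplus H^1(M_{cv},\rho)$. At a split place where $\lambda$ ramifies it is $\lambda_v\otimes\tilde\rho$, and at the inert place it is the line $\lambda_w\otimes\rho$. These are self-orthogonal because $\lambda^c=-\lambda$ and $\lambda\cup\lambda=0$. Elsewhere the condition is the unramified one.

For a module with an alternating pairing, the dimensions of the Selmer groups of two self-dual systems $(B_v)$ and $(B'_v)$ differ modulo $2$ by $\sum_v\dim B_v/(B_v\cap B_v')$. This is \cite[Theorem 1.4]{MR07}, whose proof is the same over any finite field of odd characteristic. Compare $\lambda$ with $0$. A split place contributes $\dim\tilde\rho$, which is even, and the inert place contributes $1$.
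\end{proof}

\subsection{Lowering the dimension}
Put
\[
d(\lambda)=\sum_\rho\bigl(\dim A_\lambda(\rho)+\dim A^0_\lambda(\rho)\bigr),
\]
where $\rho$ runs through the irreducible constituents of $\Ind_H^M\F$. Let $\lambda$ be a twist and let $(A,B)$ be $(A_\lambda(\rho),B_\lambda(\rho))$ or $(A^0_\lambda(\rho),B^0_\lambda(\rho))$. Take $a\in A$ and $b\in B$.

The classes $a$, $b$ and $\lambda$ restrict to homomorphisms on $G_{N'}$. Let $V_0$ be the quotient of $G_{N_n}$ by the common kernel of these homomorphisms and their $G_\Q$-conjugates. It is a finite $\F_\ell[G]$-module, and $V=V_0\otimes\F$ is semisimple. We view $a$, $b$ and $\lambda$ as $G_M$-equivariant linear maps on $V$. By Shapiro's lemma $a$ and $b$ also give $G_{M^+}$-equivariant maps
\[
\tilde a:V\to\tilde\rho^*(1),\qquad\tilde b:V\to\tilde\rho .
\]
Since $\lambda$ ramifies outside $\ell$, it is non-zero on $V$. Its kernel $V'$ is stable under $G_{M^+}$.

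\begin{lemma}\label{L:lower}
Suppose that the quadratic form $g\mapsto\langle\tilde a(g),\tilde b(g)\rangle$ is not identically zero on $V'$. Then there is a twist $\lambda+x\kappa$, with $\kappa$ standard, such that $d(\lambda+x\kappa)<d(\lambda)$.
\end{lemma}

\begin{proof}
Extend each embedding $\sigma$ of $M$ to an element of $G$. Consider the rational function
\[
h(g)=\sum_{\sigma:\,m_\sigma\neq0}m_\sigma\,\omega(\sigma)\,\frac{\langle a(\sigma^{-1}g),b(\sigma^{-1}g)\rangle}{\lambda(\sigma^{-1}g)}
\]
on $V$, and let $\Pi(g)$ be the product of its denominators. The terms $\sigma=1$ and $\sigma=c$ add up to $m_1\langle\tilde a(g),\tilde b(g)\rangle/\lambda(g)$.

\emph{Step 1: $h$ has a pole along $V'$.} It suffices to show that no other denominator is proportional to $\lambda$. In case (II) there is no other denominator. In case (I), take $g$ in the inertia group of the prime $\fq_1$ used to define $\kappa_1$, with $\lambda(g)\neq0$. By \eqref{E:kappa}, $\lambda(\sigma^{-1}\gamma^{-1}g)$ is $m_{\gamma\sigma}$ times a constant independent of $\sigma$ and of $\gamma\in G$. So if $\lambda\circ\sigma^{-1}$ is proportional to $\lambda$, then $m_{\gamma\sigma}=\pm m_\gamma$ for all $\gamma$, with a fixed sign. As $\Sigma$ is primitive, this forces $\sigma\in\{1,c\}$.

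\emph{Step 2: choice of Frobenius elements.} Decompose $V_0$ into eigenspaces for $\Gal(N'/N)$. The form $\lambda$ factors through the trivial eigenspace. By Step 1, $h$ is therefore not a function of the $\omega$-component alone. So the polynomial
\[
\Pi(g_1)^2\,\Pi(g_2)^2\,\bigl(h(g_1)-h(g_2)\bigr)
\]
is non-zero on the space of pairs having the same $\omega$-component. Its degree is at most $4[M:\Q]+1<\ell$, so it is non-zero at some such pair $g_1,g_2\in V_0$.

The group $G_N$ acts through the cyclotomic character on the Galois group of the Kummer extension of $N_n$ generated by the $\ell^n$-th roots of $N^\times$. Hence $g_1$ and $g_2$ lift to elements of $G_{N_n}$ that agree on this extension. Let $\kappa$ be a standard character built from these lifts, with Frobenius elements mapping to $g_1,g_2$ in $V_0$, and with $S$ containing the ramified places of $\lambda$.

\emph{Step 3: the effect on Selmer groups.} Let $Z$ be the set of ramified places of $\kappa$. Since $\Pi(g_i)\neq0$, at each $v\in Z$ the character $\lambda_v$ is a non-zero multiple of $\ord_v$. Let $\tilde A\supset A$ be obtained by dropping the conditions at $Z$. For $v\in Z$ we have $H^1(M_v,\rho^*(1))=M_v^\times\otimes\rho^*$. So the $\lambda_v$ and the $\kappa_v$ define linear maps
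\[
f_0,f_1:\tilde A\longrightarrow\bigoplus_{v\in Z}\rho^* .
\]
We have $A=\ker f_0$. The corresponding group for $\lambda+x\kappa$ is $\ker(f_0+xf_1)$, since the conditions outside $Z$ do not change. For all but finitely many $x\in\F$ its dimension is at most $\dim A$. This applies to every term of $d(\lambda)$. The inequality is strict for all but finitely many $x$ if $f_1(\ker f_0)\not\subset\operatorname{im}f_0$.

For $v\in Z$ write $b_v=\lambda_v\otimes\beta_v$, where $\beta_v=b(\mathrm{Frob}_v)/\lambda(\mathrm{Frob}_v)$. By global reciprocity, $\beta=(\beta_v)$ annihilates the image of $f_0$. Now take $v=\sigma^{-1}(\fq_1)$, whose Frobenius element is $\sigma^{-1}g_1\in V_0$. For a unit $u$ at $v$ we have $\kappa_v(u)=-m_\sigma\log_{\fq_1}\sigma u$. Modulo $\ell$, the symbol $\log_{\fq_1}\sigma u$ is $\omega(\sigma)$ times the value of the Kummer cocycle of $u$ at $\mathrm{Frob}_v$. The same holds for $\fq_2$ with the opposite sign. Therefore
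\[
\langle f_1(a),\beta\rangle=h(g_2)-h(g_1)\neq0 ,
\]
and $f_1(a)\notin\operatorname{im}f_0$.
\end{proof}

\begin{proposition}\label{P:kill}
There is a constant $C$, independent of $n$, with the following property. Every standard character, and every character of inert type, is the first term $\kappa_1$ of a twist $\lambda$ with at most $C$ terms such that $\dim A_\lambda(\rho)\leq1$ for symplectic $\rho$ and $A_\lambda(\rho)=0$ for all other irreducible $\rho$.
\end{proposition}

\begin{proof}
The number of ramified places of $\kappa_1$ is bounded, so $d(\kappa_1)$ is bounded independently of $n$. Apply Lemma \ref{L:lower} as long as possible. After a bounded number of steps we reach a twist $\lambda$ such that
\begin{equation}\label{E:vanish}
\langle\tilde a(g),\tilde b(g)\rangle=0\quad\text{on }V'
\end{equation}
for every pair $(A,B)$ and all $a\in A$, $b\in B$.

Let $\pi$ be an irreducible representation of $\Gal(N'/M^+)$. Call a class of $H^1(M^+,\pi)$ \emph{negligible} if it vanishes on $V'$. Its restriction to $G_{N_n}$ is then $\lambda$ times a vector on which $G_{M^+}$ acts through $\eta$. The group $\Gal(N_n/M^+)$ is the product of $\Gal(N'/M^+)$ and a cyclic $\ell$-group. By inflation and restriction, the negligible classes are therefore multiples of $\lambda$ if $\pi=\eta$, multiples of the class $\lambda_{\rm cyc}$ of the cyclotomic $\Z_\ell$-extension if $\pi=1$, and zero otherwise. Note that neither $1$ nor $\eta$ occurs in any $\tilde\rho^*(1)$.

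\emph{Self-dual $\rho$.} Identify $A_\lambda(\rho)$ with $B_\lambda(\rho)$. If $a$ and $b$ are linearly independent, then $(\tilde a,\tilde b):V'\to\tilde\rho\oplus\tilde\rho$ is surjective by Schur's lemma. This contradicts \eqref{E:vanish}, so the dimension is at most $1$. If the pairing is symmetric, then $a=b\neq0$ also contradicts \eqref{E:vanish}, so the dimension is $0$.

For the remaining $\rho$, the modules $\tilde a(V')$ and $\tilde b(V')$ have no common constituent. So $V'$ surjects onto their direct sum, and \eqref{E:vanish} says that they are orthogonal. Thus
\begin{itemize}
\item[$(*)$] for each constituent $\pi$ of $\tilde\rho$, either the $\pi^*(1)$-component of $a$ is zero or the $\pi$-component of $b$ is negligible.
\end{itemize}

\emph{$\tilde\rho$ irreducible, $\rho$ not self-dual.} By $(*)$ one of $A_\lambda(\rho)$ and $B_\lambda(\rho)$ vanishes. By \eqref{E:GW} both do.

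\emph{$\tilde\rho=\pi\oplus\pi\eta$.} We first show that $A^0_\lambda(\rho)=0$. The conditions defining $A^0_\lambda(\rho)$ and $B^0_\lambda(\rho)$ are stable under $c$. So these groups split into dual pairs $(A^0(\pi),B^0(\pi))$ over $M^+$, one for each constituent. The Greenberg--Wiles formula gives
\[
\dim B^0(\pi)-\dim A^0(\pi)=h^0(\pi)+[M^+:\Q]\dim\pi-\sum_{v\mid\infty}h^0_v(\pi)+\iota_\pi .
\]
Here $\iota_\pi$ comes from the inert place: it is $-\iota$ for $\pi=1$, it is $\iota$ for $\pi=\eta$, and it is $0$ otherwise. Let $(r_1,r_2)$ be the signature of $M^+$. For $\pi=1$ the right side is $1+r_2-\iota$, which is at least $1$ because $r_2\geq1$ in case (II). For $\pi=\eta$ it is $r_1+r_2+\iota\geq1$. For other $\pi$ it is at least $0$. So if $A^0(\pi)\neq0$, then $B^0(\pi)$ contains a class that is not negligible, contrary to $(*)$. Hence $A^0_\lambda(\rho)=0$.

Now suppose that $0\neq a\in A_\lambda(\rho)$. If one of its two components were zero, then $a$ would be an eigenvector for $c$. Being trivial at $\Sigma_\ell$, it would be trivial at $\overline\Sigma_\ell$ too, and so lie in $A^0_\lambda(\rho)=0$. Both components are therefore non-zero. By $(*)$ both components of every $b\in B_\lambda(\rho)$ are negligible. If $\rho\neq1$ this gives $B_\lambda(\rho)=0$. If $\rho=1$ it gives $B_\lambda(\rho)\subset\F\lambda$, since $\lambda_{\rm cyc}$ ramifies at $\overline\Sigma_\ell$. Either conclusion contradicts \eqref{E:GW}.
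\end{proof}

\begin{corollary}\label{C:twist}
Let $\iota=0$ in case (I), and $\iota\in\{0,1\}$ in case (II). Suppose that $s(\rho)\equiv\iota\bmod2$ for every symplectic $\rho$. Then, for $n$ large, there are a twist $\sum x_i\kappa_i$ with this value of $\iota$ and roots of unity $\zeta_i\in\mu_{\ell^n}$, with $\zeta_1\neq1$, such that
\[
L(\phi\xi,0)\neq0\qquad\text{for }\xi=\prod_i\zeta_i^{\kappa_i}.
\]
\end{corollary}

\begin{proof}
Take $\lambda$ as in Proposition \ref{P:kill}. By Lemma \ref{L:parity} and \eqref{E:shapiro} we have $A_\lambda(H)=0$. The number of ramified places is bounded independently of $n$, so Theorem \ref{T:CNF} applies for $n$ large. The $L$-function over $H$ is a product of entire Hecke $L$-functions over $L$, and one of these is $L(\phi\xi,s)$.
\end{proof}

\section{Parity and root numbers}\label{S:root}

We compute local constants with the additive character obtained from $\Q$ by the trace. Let $V$ be a unitary representation of the Weil group of $M$ with $V^c\simeq V^*$. At a place of $M^+$ that splits as $w\cdot cw$, the product of the two local constants is
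\begin{equation}\label{E:split}
\varepsilon(V_w)\,\varepsilon(V_w^*)=\det V_w(-1).
\end{equation}

\subsection{Characters}

\begin{proposition}\label{P:parityII}
In case (II), for every good prime, $W(\phi)=(-1)^{s(\chi_\phi)}$.
\end{proposition}

\begin{proof}
The only constituent of level $1$ is $\chi$. It is symplectic, since $\det\tilde\chi=\omega$. Apply Corollary \ref{C:twist} with $\iota\equiv s(\chi)\bmod 2$. The character $\xi$ has odd order and $\xi^c=\xi^{-1}$. So $\phi\xi$ is conjugate-symplectic, and $L(\phi\xi,0)\neq0$ forces $W(\phi\xi)=1$.

It remains to see that $W(\phi\xi)=(-1)^\iota W(\phi)$. By \eqref{E:split}, the split places contribute the same factor to both root numbers. At a non-split place where $\xi$ is unramified, $\xi$ is locally trivial. Suppose that $\iota=1$, and let $w$ be the inert place. Then $\xi_w$ has conductor exponent $1$ because $\zeta_1\neq1$, and $\phi^u_w$ is the unramified quadratic character. Hence $\varepsilon(\phi^u_w\xi_w)=-\varepsilon(\xi_w)$, while $\varepsilon(\phi_w^u)=1$. Since $\xi_w$ is trivial on $(M_v^+)^\times$, the theorem of Fr\"ohlich and Queyrut \cite{FQ} says that $\varepsilon(\xi_w)$ is the value of $\xi_w$ at a non-zero element of trace zero. This value is $\pm1$ and has odd order, so it is $1$.
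\end{proof}

\subsection{Artin twists}
An Artin representation $\tau$ of $G_K$ is \emph{conjugate-orthogonal} if it extends to an action of $G_{K^+}$ in which the elements outside $G_K$ act antilinearly. Equivalently, $\Ind_K^{K^+}\tau$ has an invariant non-degenerate symmetric form for which $\tau$ is isotropic. In that case $\Ind_K^{K^+}(\tau\otimes\psi^u\nu^j)$ is symplectic.

\begin{lemma}\label{L:constant}
For $\tau$ conjugate-orthogonal, $W(\tau\otimes\psi\nu^j)$ is independent of $j\geq0$.
\end{lemma}

\begin{proof}
Put $g=[K^+:\Q]$ and replace $j$ by $j+1$. The archimedean constants change in total by $(-1)^{g\dim\tau}$. At a non-split finite place $\nu$ is locally trivial, because the Frobenius element in $\Gamma$ is both fixed and inverted by $c$. The character $\nu$ is unramified outside $p$. So by \eqref{E:split} the split places change by $\prod_{w\in\Sigma_p}\nu_w(-1)^{\dim\tau}$. As $\Gamma$ is torsion-free, $\hat\nu$ is trivial on $-1\in K_w^\times$. This means that $\nu_w(-1)=(-1)^{[K_w:\Q_p]}$. These local degrees add up to $g$, so the two signs cancel.
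\end{proof}

The next lemma is an induction theorem. Its proof follows the topological method of Snaith \cite{Snaith}.

\begin{lemma}\label{L:Brauer}
Every conjugate-orthogonal $\tau$ is an integral linear combination of representations of the following two kinds, where $\vartheta$ is a character of finite order of an extension $L'$ of $K$:
\begin{enumerate}
\item[(a)] $\tau'\oplus(\tau'^*)^c$, with $\tau'=\Ind_{L'}^K\vartheta$;
\item[(b)] $\Ind_{L'}^K\vartheta$, where $L'=F'K$ is quadratic over a field $F'\supset K^+$ that is not totally real, and $\vartheta$ is trivial on the ideles of $F'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J$ be a finite quotient of $G_{K^+}$ through which the extended action factors. Choose a $J$-invariant hermitian norm on $\tau$. Let $X$ be the manifold of unordered decompositions of $\tau$ into orthogonal lines. It is the quotient of a unitary group by the normaliser of a maximal torus, so it has the rational homology of a point. An equivariant triangulation of $X$ thus writes the trivial representation of $J$ as an alternating sum of permutation representations on orbits of points of $X$.

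Tensor this identity with $\tau$. The stabiliser of a point of $X$ permutes the corresponding lines. So $\tau$ is an integral combination of representations induced from lines, each with an action of a subgroup $J'\subset J$. If $J'$ acts linearly on the line, we get a term of kind (a). Otherwise let $F'$ be the fixed field of $J'$. An antilinear isometry of a line has square $1$, so the resulting character $\vartheta$ of $G_{F'K}$ is trivial on the image of the transfer. This gives a term of kind (b), except that $F'$ may be totally real.

To remove that possibility, choose an $S_4$-extension of $\Q$ that is linearly disjoint from $L'$ and in which complex conjugation is a transposition. The permutation characters of $S_4$ on four letters, three pairings and six pairs satisfy $1=\pi_4+\pi_3-\pi_6$. None of the three corresponding fields is totally real. Tensoring with this identity replaces $F'$ by its composita with these fields.
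\end{proof}

\begin{proposition}\label{P:parityI}
Let $\phi=\vartheta\psi$ be a character of $L$ of type $0$, with $\vartheta$ of finite order. Suppose that $W(\tau\otimes\psi)=1$ for every irreducible conjugate-orthogonal $\tau\subset\Ind_L^K\vartheta$. Then there is a good prime for which, in case (I), $s(\rho)$ is even for every symplectic $\rho$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{L:Brauer} to each such $\tau$. Take $N$ large enough to split all the Artin representations that occur. By Lemma \ref{L:good}, choose a prime that is good for $\phi$, for $\psi$, and for all the characters $\vartheta'\psi$ with $\vartheta'$ arising from Lemma \ref{L:Brauer}. For a representation $\tau$ of $\Gal(N/K)$ let $\bar\tau$ be its reduction, and put $\rho_\tau=\bar\tau^*\otimes\chi_\psi$.

Since $\ell\nmid[N:\Q]$, reduction preserves irreducibility and the dimensions of spaces of invariant forms. So the constituents of level $1$ are the $\rho_\tau$ with $\tau\subset\Ind_L^K\vartheta$ irreducible, and $\rho_\tau$ is symplectic exactly when $\tau$ is conjugate-orthogonal. It is thus enough to prove that
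\[
(-1)^{s(\rho_\tau)}=W(\tau\otimes\psi)
\]
for these $\tau$. Both sides are multiplicative in direct sums and invariant under induction. For a term of kind (a), the left side is $1$ by \eqref{E:dual}, and the right side is $1$ because $W(V)W(V^*)=1$. For a term of kind (b), the equality is Proposition \ref{P:parityII}.
\end{proof}

\section{$p$-adic interpolation and central values of Hecke $L$-series}

\subsection{Passing from one prime to another}
We use two results on critical values.

The first is the interpolation theorem of Kings and Sprang \cite[\S5]{KS}. Let $q$ be a prime, with an embedding $\overline\Q\to\C_q$ for which $\Sigma$ is ordinary, and let $\ff\neq\cO_L$ be an ideal prime to $q$. There is a bounded measure $\mu$ on $\Gal(L(q^\infty\ff)/L)$ with the following property. For every critical character $\phi$ with CM type $\Sigma$ and conductor dividing $q^\infty\ff$, the integral $\int\hat\phi\,d\mu$ equals $L(\phi,0)$ up to periods, non-zero constants (including a Gauss sum), and finitely many Euler factors $1-\phi(v)^{\pm1}\N v^a$ with $a\in\Z$. For $\phi$ of type $j\geq0$ these factors are non-zero, because $|\phi(v)|=\N v^{-1/2}$. So for such $\phi$
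\begin{equation}\label{E:KS}
\int\hat\phi\,d\mu=0\quad\Longleftrightarrow\quad L(\phi,0)=0 .
\end{equation}

The second is Deligne's conjecture for Hecke characters, proved by Kufner \cite{Kufner}. We need only one consequence: if $\phi$ is critical and $L(\phi,0)=0$, then $L(\sigma\circ\phi,0)=0$ for all $\sigma\in G_\Q$. This is used only for Theorem \ref{T2}.

Call a character $\phi$ of $L$ of type $0$ \emph{null} if $L(\phi\nu^k,0)=0$ for all $k\geq0$.

\begin{lemma}\label{L:propagate}
Let $\phi$ be null. Let $\fq$ lie over a prime $q\neq p$ that splits completely in $N_n$, and let $\zeta\in\mu_{\ell^n}$. Then $\phi\cdot\zeta^{\log_\fq\circ\,\nu}$ is null.
\end{lemma}

\begin{proof}
Use an embedding $\overline\Q\to\C_q$ inducing $\fq$. Then $\Sigma$ is ordinary, and the $q$-adic avatar $\hat\nu$ takes values in $\Z_q^\times$. Take $\ff$ divisible by the prime-to-$q$ parts of the conductors of $\phi$ and $\nu$. By \eqref{E:KS}, all the moments of the measure $\hat\nu_*(\hat\phi\,\mu)$ on $\Z_q^\times$ vanish. Polynomials are dense among continuous functions, so this measure is zero. The avatar of $\nu^k\zeta^{\log_\fq\circ\,\nu}$ is a continuous function of $\hat\nu$. Its integral against $\hat\phi\,\mu$ is therefore zero, and \eqref{E:KS} applies again.
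\end{proof}

\subsection{Non-vanishing}
The next theorem contains both results of the introduction.

\begin{theorem}\label{T:final}
Let $\phi$ be an unobstructed character of $L$ of type $j\geq0$. There are only finitely many pairs $(k,\xi)$, with $k\geq-j$ an integer and $\xi$ a character of $\Gamma$ of finite order, such that $L(\phi\nu^k\xi,0)=0$.
\end{theorem}

\begin{proof}
Write $\phi=\phi_0\nu^j$ and $\phi_0=\vartheta\psi$, with $\vartheta$ of finite order. We first show that $\phi_0$ is not null.

Let $\tau\subset\Ind_L^K\vartheta$ be irreducible and conjugate-orthogonal. Then $\Ind_K^\Q(\tau\otimes\psi^u\nu^j)$ is a symplectic subrepresentation of $\Ind_L^\Q\phi^u$. It is a sum of irreducible symplectic representations and of pairs $V\oplus V^*$. As $\phi$ is unobstructed, its root number is $1$. By Lemma \ref{L:constant}, $W(\tau\otimes\psi)=1$. Proposition \ref{P:parityI} and case (I) of Corollary \ref{C:twist} now give standard characters $\kappa_i$ and roots of unity $\zeta_i$ with
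\[
L\Bigl(\phi_0\prod_i\zeta_i^{\kappa_i},0\Bigr)\neq0 .
\]
If $\phi_0$ were null, then \eqref{E:nu} and repeated use of Lemma \ref{L:propagate} would show that this value is zero. So $\phi_0$ is not null.

Now use the measure $\mu$ at $p$, and let $\gamma$ generate $\Gamma$. The push-forward of $\hat\phi_0\,\mu$ to $\Gamma$ is a power series $P$ with bounded coefficients. By \eqref{E:KS}, for $k\geq0$,
\[
P\bigl(\hat\nu(\gamma)^k\xi(\gamma)-1\bigr)=0\quad\Longleftrightarrow\quad L(\phi_0\nu^k\xi,0)=0 .
\]
Distinct pairs $(k,\xi)$ give distinct points, and we have just shown that $P\neq0$. The points for which $\xi$ has bounded order lie in a closed disc of radius less than $1$. There $P$ has only finitely many zeros.

Suppose that there are zeros $(k,\xi)$ with $\xi$ of arbitrarily large order $p^a$. By Kufner's theorem, $(k,\sigma\circ\xi)$ is also a zero whenever $\sigma$ fixes the values of $\phi_0$ and $\nu$. For $a$ large this gives $\gg p^a$ zeros, each of valuation $1/(p^{a-1}(p-1))$. The sum of the valuations of the non-zero roots of $P$ in the open unit disc would then be infinite. By the Newton polygon, this is impossible for a non-zero series with bounded coefficients.
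\end{proof}

Theorem \ref{T2} is the case $k=0$. For Theorem \ref{T1}, choose any $p$ that splits completely in $K$, and an integer $a\geq1$ such that $\nu^a$ is everywhere unramified. Every character of conductor dividing $\ff$ and of type $j\geq0$ has the form $\phi_1\nu^{ak}$ with $k\geq0$, where $\phi_1$ has conductor dividing $\ff$ and type less than $a$. There are finitely many such $\phi_1$. Apply Theorem \ref{T:final} to each family $(\phi_1\nu^{ak})_{k\geq0}$ that contains an unobstructed character. \qed

\end{document}
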